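\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[theorem]{Remarks}
\numberwithin{equation}{section}

\newcommand\bC{{\mathbb C}}
\newcommand\bF{{\mathbb F}}
\newcommand\bP{{\mathbb P}}
\newcommand\bQ{{\mathbb Q}}
\newcommand\bR{{\mathbb R}}
\newcommand\bT{{\mathbb T}}
\newcommand\bZ{{\mathbb Z}}
\newcommand\cO{{\mathcal O}}
\newcommand\fn{{\mathfrak n}}
\newcommand\fp{{\mathfrak p}}
\newcommand\ad{\operatorname{ad}}
\newcommand\diag{\operatorname{diag}}
\newcommand\dlog{\operatorname{dlog}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Cer{\operatorname{Cer}}
\newcommand\CH{\operatorname{CH}}
\newcommand\Gal{\operatorname{Gal}}
\newcommand\GSp{\operatorname{GSp}}
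\newcommand\Hom{\operatorname{Hom}}
\newcommand\Res{\operatorname{Res}}

\title{On the Ceresa cycles of Fermat quotients}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a curve of genus at least $2$ which is an abelian cover of the
projective line, branched at three points and of degree prime to $6$,
we show that its Ceresa cycle has finite order modulo algebraic
equivalence if and only if the curve is hyperelliptic. In particular,
this decides the question for all Fermat quotients of prime degree.
\end{abstract}

\maketitle

\section{Introduction}

A smooth projective complex curve $C$, embedded in its Jacobian $J$,
defines the homologically trivial cycle $C-(-1)_*C$. This cycle is
algebraically trivial when $C$ is hyperelliptic, but not when $C$ is very
general of genus at least $3$, by a theorem of Ceresa \cite{Ce83}.
Individual curves are much harder to treat. The classical test cases are
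the Fermat curves and their quotients
\begin{equation}\label{eqn:quot}
y^N=x^a(1-x)^b .
\end{equation}

\medskip

Harris \cite{Ha83} showed that the Ceresa cycle of the Fermat quartic is
not algebraically trivial. Bloch \cite{Bl84} proved that it has infinite
order modulo algebraic equivalence, and Kimura \cite{Ki00} did the same
for the Klein quartic, a quotient of degree $7$. Otsubo \cite{Ot12} and
Tadokoro \cite{Ta10} obtained criteria in terms of hypergeometric values.
These give non-triviality in any example where a numerical test succeeds,
but infinite order would require an irrationality statement. Modulo
\emph{rational} equivalence, infinite order was proved for many Fermat
curves by Eskandari and Murty \cite{EM21}, and for certain quotients by
Nemoto \cite{Ne24}. In the other direction, there are non-hyperelliptic
quotients of degrees $9$ and $12$ with torsion Ceresa cycle
(see \cite{BS21,LiS21,LaS24}). The recent method of Shnidman and Sweeting
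\cite{SS26} uses primes of bad semistable reduction, whereas the Jacobians
of the curves (\ref{eqn:quot}) have potentially good reduction everywhere.

\medskip

In this paper we consider all abelian covers of $\bP^1$ branched at three
points, of degree prime to $6$ and genus at least $2$. We show that
\emph{the Ceresa cycle of such a cover has finite order modulo algebraic
equivalence if and only if the curve is hyperelliptic}
(Theorem \ref{thm:main}). The examples just mentioned show that some
condition on the degree is needed.

\medskip

The main case is that of a prime degree $\ell$. Here we prove more: on a
non-hyperelliptic quotient, every triple of distinct non-trivial characters
with product $1$ carries a non-zero component of the $\ell$-adic Ceresa
class (Theorem \ref{thm:components}). By work of Hain and Matsumoto
\cite{HM05}, the vanishing of such a component gives a Galois-fixed point
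on an affine line, which parametrizes triangular representations of the
fundamental group of $\bP^1\setminus\{0,1,\infty\}$
(Lemma \ref{lem:rep}). We let the Galois elements of weights $3$ and $5$
in Ihara's theory act on that line. The obstruction to a common fixed
point is, to first order, a product of two Vandermonde determinants
(Lemma \ref{lem:comp}), one of which vanishes exactly for the
hyperelliptic quotients.

\medskip

This does not settle composite degrees, since all quotients of prime
degree may then be rational or hyperelliptic. For these covers we follow
Bloch's strategy in \cite{Bl84}, which is to play the reduction of a cycle
against the absence of Galois-invariant torsion. We detect the reduction
by its $p$-primary part in characteristic $p=2$ or $3$, using a residue
attached to three locally exact differentials (Lemma \ref{lem:tau}). The
outcome is a criterion that involves only linear inequalities
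(Proposition \ref{prop:crit}).

\medskip

We do not classify the covers whose degree is divisible by $2$ or $3$.
It would be interesting to know whether only finitely many of them are
non-hyperelliptic with torsion Ceresa cycle.

\bigskip

\noindent
{\bf Notation and conventions.}
We denote by $\Cer(C)$ the class of $C-(-1)_*C$ in the group of
$1$-cycles on $J$ modulo algebraic equivalence, tensored with $\bQ$. It
does not depend on the base point. If $C$ dominates $C'$ and $\Cer(C)=0$,
then $\Cer(C')=0$, as one sees by pushing forward under the norm map.

Let
$$
\bT:=\{(u_1,u_2,u_3)\in(\bR/\bZ)^3 \mid u_1+u_2+u_3=0\},
$$
and let $\Sigma\subset\bT$ be the image of the set of triples of positive
real numbers with sum $1$. The Fermat curve $x_1^N+x_2^N+x_3^N=0$ is an
abelian cover of the projective line $t_1+t_2+t_3=0$, via $t_j=x_j^N$. The
character group of its Galois group is the $N$-torsion of $\bT$.

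For a finite subgroup $\Gamma\subset\bT$ of exponent $N$, we denote by
$C_\Gamma$ the intermediate cover whose Galois group $G$ has character
group $\Gamma$. Every abelian cover branched at three points arises in
this way, and $C_\Gamma$ dominates $C_{\Gamma'}$ if $\Gamma'\subset\Gamma$.
The curve $C_\Gamma$ and its $G$-action are defined over $K:=\bQ(\mu_N)$,
with good reduction at the primes not dividing $N$. We put
$\Gal_K:=\Gal(\bar K/K)$.

Recall that $H^1(C_\Gamma,\bC)$ is a sum of eigenlines for $G$, indexed by
the $u\in\Gamma$ with no zero coordinate, and that the line of $u$ has
type $(1,0)$ exactly when $u\in\Sigma$ (see e.g.\ \cite[Sec.~4]{Ot12}).

We say that $\Gamma$ is \emph{special} if it is contained in one of the
six circles $\{u_i=0\}$, $\{u_i=u_j\}$. In the first case $C_\Gamma$ is
rational. In the second case it has the equation $y^N=x(1-x)$, and so is a
double cover of $\bP^1$.

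\section{Covers of prime degree}

\subsection{Triangular representations}

We begin with a remark on Hodge structures, valid for any $\Gamma$. Put
$C=C_\Gamma$, and let $\chi$ be a character of $G^3$ whose three components
lie in $\Gamma\cap\Sigma$. Denote by $e_\chi\in\bZ[1/N][G^3]$ the sum of the
idempotents of the Galois conjugates of $\chi$.

\begin{lemma}\label{lem:hodge}
{\rm (i)} $e_\chi$ kills every K\"unneth component of $H^*(C^3,\bQ)$ other
than $H^1(C,\bQ)^{\otimes3}$.

\smallskip

\noindent
{\rm (ii)} $e_\chi H^3(C^3,\bQ)$ has no non-zero Hodge substructure of type
$\{(2,1),(1,2)\}$.
\end{lemma}

\begin{proof}
(i) holds since $G$ acts trivially on $H^0(C)$ and $H^2(C)$.

(ii) This space has dimension $1$ over the field $e_\chi\bQ[G^3]$. Its
largest substructure of the stated type is stable under that field. It is
not the whole space, since the line of $\chi$ has type $(3,0)$.
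\end{proof}

In the rest of this section, $\ell\geq7$ is a prime and $\Gamma$ is
generated by $(a,b,c)/\ell$, where $a,b,c\in\bF_\ell$ are non-zero and
pairwise distinct, with $a+b+c=0$. These are exactly the non-special groups
of order $\ell$. We fix non-zero, pairwise distinct
$h_1,h_2,h_3\in\bF_\ell$ such that $h_1+h_2+h_3=0$.

Let $F$ be the geometric pro-$\ell$ fundamental group of the line minus the
three branch points. It is freely generated by loops $x,y$ around the first
two of them. Let $E:=\bQ_\ell(\zeta)$, where $\zeta$ is a primitive
$\ell$-th root of unity, and let $\theta:F\to G\to E^*$ be the character
such that $\theta(x)=\zeta^a$ and $\theta(y)=\zeta^b$. Then
$$
V:=T_\ell(J)\otimes E=\bigoplus_{h\in\bF_\ell^*}V_h,
$$
where $V_h$ is a $\Gal_K$-stable line on which $G$ acts by $\theta^h$.

As a base point $o\in C(K)$ we take the unique point over the first branch
point. The $\ell$-adic Abel--Jacobi image of the Ceresa cycle is a class
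$$
\nu\in H^1\big(K,(\Lambda^3V)(-1)\big).
$$
We denote by $\nu_h$ its component in
$H^1\big(K,(V_{h_1}\wedge V_{h_2}\wedge V_{h_3})(-1)\big)$.

Choose $s_1,s_2,s_3\in\bF_\ell$ with $s_1-s_2=h_1$ and $s_2-s_3=h_2$; they
are pairwise distinct. Put $\pi:=\zeta-1$. For $t\in E$, define a
representation $\rho_t$ of $F$ in the group $B$ of invertible upper
triangular matrices by
$$
\rho_t(x)=\diag(\zeta^{as_1},\zeta^{as_2},\zeta^{as_3}),\qquad
\rho_t(y)=\begin{pmatrix}\zeta^{bs_1}&\pi&\pi t\\
0&\zeta^{bs_2}&\pi\\0&0&\zeta^{bs_3}\end{pmatrix}.
$$
Since the centralizer of $\rho_t(x)$ is the diagonal torus, distinct values
of $t$ give non-conjugate representations. Recall that $\Gal_K$ acts on $F$
by outer automorphisms.

\begin{lemma}\label{lem:rep}
If $\nu_h=0$, then there exists $t\in E$ such that $\rho_t\circ\sigma$ is
$B(E)$-conjugate to $\rho_t$ for all $\sigma\in\Gal_K$.
\end{lemma}

\begin{proof}
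Let $\Pi$ be the geometric pro-$\ell$ fundamental group of $(C,o)$, and let
$\fp$ be the Lie algebra over $E$ of its largest quotient of nilpotency
class $2$. There is an exact sequence of $(\Gal_K\times G)$-modules
\begin{equation}\label{eqn:ext}
0\longrightarrow\fp_2\longrightarrow\fp\longrightarrow V\longrightarrow0,
\end{equation}
where $\fp_2$ is the quotient of $\Lambda^2V$ by the line of the
polarization. By \cite{HM05}, the class of (\ref{eqn:ext}) in
$H^1(K,\Hom(V,\fp_2))$ is the image of $\nu$ under a $\GSp(V)$-equivariant
linear map $(\Lambda^3V)(-1)\to\Hom(V,\fp_2)$.

Consider the maximal torus of $\GSp(V)$ that preserves each $V_h$. As
$h_i\neq\pm h_j$ for $i\neq j$, its weight on
$\Hom(V_{h_1+h_2},V_{h_1}\wedge V_{h_2})$ occurs in $(\Lambda^3V)(-1)$ only
on the line $(V_{h_1}\wedge V_{h_2}\wedge V_{h_3})(-1)$. Hence the
corresponding component of the class of (\ref{eqn:ext}) is zero. This means
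that the projection $\fp_2\to V_{h_1}\wedge V_{h_2}$ extends to a
$(\Gal_K\times G)$-equivariant map on $\fp$. Together with the projections
to $V_{h_1}$ and $V_{h_2}$, it gives an equivariant surjection of Lie
algebras
$$
\fp\longrightarrow\fn:=V_{h_1}\oplus V_{h_2}\oplus(V_{h_1}\wedge V_{h_2}).
$$

Identify $\fn$ with the strictly upper triangular matrices. Then $\Gal_K$
acts on $\fn$ through conjugation by diagonal matrices, and $G$ through
conjugation by $\diag(\theta^{s_1},\theta^{s_2},\theta^{s_3})$. By
exponentiating, we obtain a representation $\Pi\rtimes G\to B(E)$ whose
conjugacy class is fixed by $\Gal_K$.

The group $\Pi\rtimes G$ is the pro-$\ell$ fundamental group of the
orbifold $[C/G]$. So it is a quotient of $F$, compatibly with the outer
Galois actions. Let $\rho$ be the resulting representation of $F$. After a
conjugation, $\rho(x)$ is diagonal. The entries $(1,2)$ and $(2,3)$ of
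$\rho(y)$ are then non-zero, since $\fp\to\fn$ is onto. A diagonal
conjugation now brings $\rho$ to the form $\rho_t$.
\end{proof}

\subsection{Galois elements of weights three and five}

We recall some results of Ihara (see \cite{Ih91,Ih02}). Let $H$ be the
absolute Galois group of $\bQ(\mu_{\ell^\infty})$. The outer action of
$\sigma\in H$ on $F$ is represented by
\begin{equation}\label{eqn:ihara}
x\longmapsto x,\qquad y\longmapsto f_\sigma^{-1}yf_\sigma,\qquad
f_\sigma\in[F,F].
\end{equation}
Let $F=F^1\supset F^2\supset\cdots$ be the lower central series. Its
associated graded is the free Lie algebra over $\bZ_\ell$ on the classes
$X,Y$ of $x,y$. If $f_\sigma\in F^m$, then its class in $F^m/F^{m+1}$ lies in
the degree $m$ part of the stable derivation algebra. That part is zero for
$m=2,4$. For $m=3,5$ it has rank one, and is spanned over $\bQ_\ell$ by
\begin{equation}\label{eqn:psi}
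\begin{aligned}
\psi_3&=[Z,P],\\
\psi_5&=\sum_{W\in\{X,Y,Z\}}[Z,[W,[W,P]]]-[P,[Y-X,P]],
\end{aligned}
\end{equation}
where $Z:=-X-Y$ and $P:=[X,Y]$. (The usual expression for the second
generator is $g(X,Y)-g(Y,X)$, with
$$
g=2[X,[X,[X,P]]]+4[X,[X,[Y,P]]]-3[P,[X,P]].
$$
It equals $-\psi_5$, by the Jacobi identity.) Finally, for $m=3,5$ and
$f_\sigma\in F^m$, the coefficient of $\ad(X)^{m-1}Y$ in the class of
$f_\sigma$ is
\begin{equation}\label{eqn:soule}
\pm\frac{\kappa_m(\sigma)}{(1-\ell^{m-1})(m-1)!},
\end{equation}
where $\kappa_m:H\to\bZ_\ell(m)$ is the Soul\'e character.

\begin{lemma}\label{lem:soule}
For $m=3$ and $m=5$, there exists $\sigma_m\in H$ such that $f_{\sigma_m}$
lies in $F^m$ and has class $\varepsilon_m\psi_m$, where
$\varepsilon_m\in\bZ_\ell^*$.
\end{lemma}

\begin{proof}
The character $\kappa_m$ is surjective if and only if
$\prod_{j=1}^{\ell-1}(1-\zeta^j)^{j^{m-1}}$ is not an $\ell$-th power in
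$\bQ(\mu_\ell)$ (see \cite{IS87}). Since $0<m-1<\ell-1$, the theorem of Mazur
and Wiles \cite{MW84} on the index of the cyclotomic units shows that this
holds if and only if the $\omega^{1-m}$-component of the $\ell$-class group of
$\bQ(\mu_\ell)$ is zero. Here $\omega$ is the Teichm\"uller character. Modulo
$\ell$, that component is a quotient of $K_{2m-2}(\bZ)$ (see \cite{Ku92}).
Now $K_4(\bZ)=0$ by \cite{Ro00}, and $K_8(\bZ)=0$ by \cite{DEKM19}. So
$\kappa_3$ and $\kappa_5$ are surjective.

These characters are equivariant for $\Gal(\bQ(\mu_{\ell^\infty})/\bQ)$, and
$\bF_\ell(3)$ is not isomorphic to $\bF_\ell(5)$. Hence
$(\kappa_3,\kappa_5)$ is surjective as well. Choose $\sigma_3$ and $\sigma_5$
with images $(1,0)$ and $(0,1)$. Then $f_{\sigma_3}\in F^3$ and
$f_{\sigma_5}\in F^5$ by the facts above. We conclude by (\ref{eqn:soule}),
since the coefficient of $\ad(X)^{m-1}Y$ in $\psi_m$ is $-1$ or $-2$.
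\end{proof}

Next, we make the action on the parameter $t$ explicit. Write
$\rho_t(x)=1+\pi X$ and $\rho_t(y)=1+\pi Y$, so that $X,Y$ now denote
matrices. By (\ref{eqn:ihara}), $\rho_t\circ\sigma$ is obtained by replacing
$Y$ with $Y':=\rho_t(f_\sigma)^{-1}Y\rho_t(f_\sigma)$. It is therefore
conjugate to $\rho_{t^\sigma}$, where
$$
t^\sigma:=\frac{Y'_{13}}{Y'_{12}Y'_{23}}.
$$
The entries $Y'_{12},Y'_{23}$ are units of $R:=\bZ_\ell[\zeta]$ that do not
depend on $t$, and $Y'_{13}$ is a polynomial in $t$ over $R$, of degree at
most $1$. Thus $t\mapsto t^\sigma$ is an affine map with coefficients in $R$.

For $t\in R$ and $\sigma=\sigma_m$, we have
$\rho_t(f_\sigma)\equiv1+\pi^m\varepsilon_m\psi_m(X,Y)$ modulo $\pi^{m+1}$.
So $Y'\equiv Y+\pi^m\varepsilon_m[Y,\psi_m(X,Y)]$, and hence
\begin{equation}\label{eqn:delta}
t^{\sigma_m}\equiv t+\pi^m\varepsilon_m\,\delta_m(t)\pmod{\pi^{m+1}}.
\end{equation}
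Here $\delta_m\in\bF_\ell[t]$ is the reduction of $D_{13}-t(D_{12}+D_{23})$,
where $D:=[Y,\psi_m(X,Y)]$.

\begin{lemma}\label{lem:comp}
The polynomial $\delta_3$ has degree $1$, and its root $t_0$ satisfies
$$
\delta_5(t_0)=\pm\frac{ah_3}{3}\,(a-b)(b-c)(c-a)\,
(h_1-h_2)(h_2-h_3)(h_3-h_1).
$$
\end{lemma}

\begin{proof}
We compute modulo $\pi$. Denote by $(n_1,n_2;n)$ the strictly upper
triangular matrix with entries $n_1,n_2,n$ in positions $(1,2)$, $(2,3)$,
$(1,3)$. With $S:=\diag(s_1,s_2,s_3)$ and $U:=(1,1;t)$, we have
$$
X=aS,\qquad Y=bS+U,\qquad Z=cS-U.
$$
Put $k:=h_1+h_2$, $d:=h_2-h_1$, $q:=h_1h_2$ and $r:=a^2+b^2+c^2$. For
$M=(n_1,n_2;n)$ we have $[S,M]=(h_1n_1,h_2n_2;kn)$ and
$[U,M]=(0,0;n_2-n_1)$. So if $\psi_m(X,Y)=M$, then
\begin{equation}\label{eqn:dm}
\delta_m(t)=bkn+n_2-n_1-bt(h_1n_1+h_2n_2).
\end{equation}

We have $P=a(h_1,h_2;kt)$ and $\psi_3=a(ch_1^2,ch_2^2;ck^2t-d)$. Since
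$k^3-h_1^3-h_2^3=3qk$, this gives
$$
\delta_3(t)=ak\big(3bcq\,t-(b-c)d\big),\qquad t_0=\frac{(b-c)d}{3bcq}.
$$
Likewise,
\begin{align*}
\sum_W[W,[W,P]]&=a\big(rh_1^3,\,rh_2^3;\,rk^3t+2(b-c)kd\big),\\
[P,[Y-X,P]]&=a\big(0,0;\,a(b-a)qd\big).
\end{align*}
Using $h_2^3-h_1^3=d(k^2-q)$, we obtain $\psi_5=a(crh_1^4,crh_2^4;n')$, where
$$
n'=crk^4t+2c(b-c)k^2d-rd(k^2-q)-a(b-a)qd.
$$
We substitute in (\ref{eqn:dm}), and use $h_2^4-h_1^4=dk(k^2-2q)$ and
$k^5-h_1^5-h_2^5=5qk(k^2-q)$. This yields
\begin{align*}
\frac{\delta_5(t)}{ak}={}&5bcrq(k^2-q)\,t+d(b-c)(2bc-r)k^2\\
&+d\big((b-2c)r-ab(b-a)\big)q .
\end{align*}
As $2b+c=b-a$, it follows that
$$
\frac{3\,\delta_5(t_0)}{akd}=2(b-c)(r+3bc)k^2-(b-a)(r+3ab)q .
$$
Finally, $r+3bc=(b-a)(c-a)$ and $r+3ab=(a-c)(b-c)$. So the right-hand side
equals $(b-c)(b-a)(c-a)(2k^2+q)$, and $2k^2+q=(h_1-h_3)(h_2-h_3)$.
\end{proof}

\subsection{Non-vanishing}

We may now prove the main results of this section.

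\begin{theorem}\label{thm:components}
Let $\Gamma$ be non-special of prime order $\ell\geq7$. Then $\nu_h\neq0$ for
all non-zero, pairwise distinct $h_1,h_2,h_3\in\bF_\ell$ with sum $0$.
\end{theorem}

\begin{proof}
Otherwise, Lemma \ref{lem:rep} gives $t\in E$ fixed by $\sigma_3$ and
$\sigma_5$. By (\ref{eqn:delta}) and Lemma \ref{lem:comp}, the affine
function $\pi^{-3}(t^{\sigma_3}-t)$ has coefficients in $R$, and its slope is
a unit. Hence $t$ lies in $R$ and reduces to $t_0$. But $\delta_5(t_0)\neq0$,
so that $t^{\sigma_5}\neq t$ by (\ref{eqn:delta}) again.
\end{proof}

\begin{corollary}\label{cor:prime}
If $\Gamma$ is non-special of prime order $\ell\geq7$, then
$\Cer(C_\Gamma)\neq0$.
\end{corollary}

\begin{proof}
Let $\Phi$ be the set of those $h\in\bF_\ell$ such that
$h(a,b,c)/\ell\in\Sigma$. It has $(\ell-1)/2$ elements. We claim that three
distinct elements of $\Phi$ have sum $0$.

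By a theorem of Dias da Silva and Hamidoune \cite{DH94}, the sums of three
distinct elements of $\Phi$ take at least $\min(\ell,3|\Phi|-8)$ values. This
proves the claim for $\ell\geq19$. For $\ell<19$ there are six non-special
groups up to permutation of the coordinates, and the following triples will
do:
{\small
$$
\begin{array}{c|cccccc}
\ell&7&11&13&13&17&17\\ \hline
a,b,c&1,2,4&1,2,8&1,2,10&1,3,9&1,2,14&1,3,13\\
h_1,h_2,h_3&1,2,4&1,3,7&1,4,8&1,3,9&1,5,11&1,4,12
\end{array}
$$}

Let $\chi$ be the corresponding character of $G^3$, and view $\Lambda^3V$ as
a direct summand of $V^{\otimes3}$. Then $e_\chi\nu\neq0$ by Theorem
\ref{thm:components}.

Assume that $\Cer(C)=0$. Then a non-zero multiple of the Ceresa cycle is
algebraically trivial over $\bar K$. Over some finite extension $L/K$, it is
the image of a divisor of degree $0$ on a smooth projective curve $D$ under a
correspondence. So a non-zero multiple of $(e_\chi\nu)|_L$ comes from
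$H^1(L,H_1(D,E))$, via the $\ell$-adic realization of a morphism of Hodge
structures
$$
H_1(D,\bQ)\longrightarrow e_\chi H_1(C,\bQ)^{\otimes3}(-1).
$$
That morphism is zero by Lemma \ref{lem:hodge}. Since restriction from $K$
to $L$ is injective on cohomology with coefficients in $E$-vector spaces, we
get $e_\chi\nu=0$, a contradiction.
\end{proof}

\section{Covers of composite degree}

\subsection{An invariant of $1$-cycles in characteristic $p$}

In this subsection, $X$ is a smooth projective variety over an algebraically
closed field $k$ of characteristic $p>0$. We fix three regular $1$-forms
$\omega_1,\omega_2,\omega_3$ on $X$ which are locally exact. The construction
below uses the product $(df,dg)\mapsto f\,dg$ modulo exact forms, which is
familiar from Raynaud's work on curves \cite{Ra82}.

The exact sequence $0\to\cO_X^p\to\cO_X\to d\cO_X\to0$ assigns to $\omega_1$
a class in $H^1(X,\cO_X^p)$. Also, two local primitives $f_2$ of $\omega_2$
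differ by a $p$-th power. So the forms $f_2\omega_3$ glue to a section of the
$\cO_X^p$-module $\Omega^1_X/d\cO_X$. The product of these two elements is a
class
$$
\eta\in H^1(X,\Omega^1_X/d\cO_X).
$$
It is $k$-trilinear in the $\omega_i$, and compatible with pull-back.

On a smooth projective variety $Y$ of dimension $n$, the trace
$H^n(Y,\Omega^n_Y)\to k$ vanishes on $dH^n(Y,\Omega^{n-1}_Y)$. Hence it
factors through the quotient $H^n(Y,\Omega^n_Y/d\Omega^{n-1}_Y)$. For a
morphism $\varphi:D\to X$ from a smooth projective curve, we may thus put
$\tau(\varphi):=\tr(\varphi^*\eta)$. Explicitly, let $f_i$ be rational
functions on $D$ with $df_i=\varphi^*\omega_i$. For each $z\in D$, choose a
$p$-th power $q_z\in k(D)$ such that $f_1-q_z$ is regular at $z$. Then, up to
a universal sign,
\begin{equation}\label{eqn:res}
\tau(\varphi)=\sum_{z\in D}\Res_z(q_z\,f_2\,df_3).
\end{equation}

\begin{lemma}\label{lem:tau}
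There is a homomorphism $\tau:\CH_1(X)\to k$ which maps $\varphi_*[D]$ to
$\tau(\varphi)$, for all $\varphi$ as above.
\end{lemma}

\begin{proof}
Clearly, $\tau(\varphi)=0$ if $\varphi$ is constant. Composing $\varphi$ with a
finite map $D'\to D$ multiplies $\tau(\varphi)$ by the degree, since this is
true for the trace on $H^1(D,\Omega^1_D)$. So $\tau$ is well defined on
$1$-cycles. By resolution of singularities for surfaces, it remains to treat
the following situation: $X$ is a smooth surface, and the cycle is a principal
divisor with smooth components.

Let $D\subset X$ be a smooth curve, with local equation $s$. The residue
gives an exact sequence
$$
0\to\Omega^2_X/d\Omega^1_X\to
\Omega^2_X(\log D)/d\Omega^1_X(\log D)\to\Omega^1_D/d\cO_D\to0 .
$$
To check exactness on the left, note that if $d(f\dlog s)$ has no residue,
then locally $f=g^p+sf'$, so that $d(f\dlog s)=d(f'ds)$. The connecting map
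from $H^1$ to $H^2$ preserves traces up to sign, as it does for the usual
residue sequence.

Let $\mathcal Z^1$ be the sheaf of closed regular $1$-forms. The closed
logarithmic $1$-forms with residue in $\bF_p$ form an extension of the
constant sheaf $\bF_p$ on $D$ by $\mathcal Z^1$. Its connecting map sends $1$
to $\pm\dlog\cO_X(D)\in H^1(X,\mathcal Z^1)$. The wedge product with
$\Omega^1_X/d\cO_X$ maps this extension to the exact sequence above. Thus
$$
\tr(\eta|_D)=\pm\tr\big(\eta\cup\dlog\cO_X(D)\big),
$$
with a sign independent of $D$. The right-hand side is additive in the line
bundle $\cO_X(D)$. So $\tau$ vanishes on principal divisors.
\end{proof}

\subsection{A criterion for non-vanishing}

We return to an arbitrary finite subgroup $\Gamma\subset\bT$, and put
$C=C_\Gamma$, $X=C^3$. Let $p\in\{2,3\}$ be prime to $|\Gamma|$. We say that a
real $3\times3$ matrix $(v_{ij})$ is \emph{$p$-admissible} for $\Gamma$ if it
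satisfies the following conditions:

\smallskip

\noindent
(a) All rows and columns have sum $1$, and the rows $v_1,v_2,v_3$ represent
elements of $\Gamma$.

\smallskip

\noindent
(b) $v_{ij}<1/p$ whenever $i\neq j$.

\smallskip

\noindent
(c) For all $i$, we have $v_{ii}<2/3$ if $p=3$, and $v_{ii}<1/4$ if $p=2$.

\smallskip

Fix such a matrix. Its entries are positive, so that $v_i\in\Sigma$. The
element $\chi_i:=-pv_i$ of $\Gamma$ lies in $\Sigma$ too, since it is
represented by the positive numbers
\begin{equation}\label{eqn:pos}
p-1-pv_{ii},\qquad 1-pv_{ij}\quad(j\neq i),
\end{equation}
whose sum is $1$. Put $\chi:=(\chi_1,\chi_2,\chi_3)$ and $e:=e_\chi$. Let
$\Delta\subset X$ be the small diagonal.

\begin{lemma}\label{lem:red}
There is a homomorphism $\tau:\CH^2(X_{\bar K})\to\bar\bF_p$ such that
$\tau(\Delta)\neq0$ and $\tau\circ g_*=\bar\chi(g)\tau$ for all $g\in G^3$,
where $\bar\chi$ is a reduction of $\chi$.
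\end{lemma}

\begin{proof}
By the specialization map at a place above $p$ (see \cite[Sec.~20.3]{Fu98}),
we may work over $\bar\bF_p$. Let $t^{v_i}$ denote the monomial
$\prod_jx_j^{Nv_{ij}}$, of degree $N$. With indices taken modulo $3$, define
rational functions on $C$ by
$$
g_i:=t_i/t^{v_i},\qquad f_i:=g_i^p\,t_{i+1}/t_i .
$$
Since the columns have sum $1$, we have $g_1g_2g_3=f_1f_2f_3=1$.

By the positivity of (\ref{eqn:pos}), $f_i$ is regular away from $t_{i+2}=0$,
and
$$
f_i+g_i^p=-g_i^p\,t_{i+2}/t_i
$$
is regular above $t_{i+2}=0$. So $df_i$ is a regular, locally exact form. It
is an eigenvector for $G$, with character $\chi_i$.

Apply Lemma \ref{lem:tau} to the pull-backs of $df_1,df_2,df_3$ under the
three projections. The transformation rule follows from trilinearity. By
(\ref{eqn:res}), $\pm\tau(\Delta)$ is the sum of the residues above $t_3=0$
of
$$
-g_1^pf_2\,df_3=-\frac{t_1}{t_2}\,\dlog f_3
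=-\frac{t_1}{t_2}\,\dlog\frac{t_1}{t_3}.
$$
This form comes from the line, where it has residue $-1$ at $t_3=0$. Hence
$\tau(\Delta)=\pm|\Gamma|\neq0$.
\end{proof}

\begin{lemma}\label{lem:inv}
The group $eH^3(X_{\bar K},\bZ/p(2))$ has no non-zero $\Gal_K$-invariant.
\end{lemma}

\begin{proof}
For $j\in(\bZ/N)^*$, let $w(j)$ be the number of indices $i$ such that
$j\chi_i\in\Sigma$. Over $\bar\bF_p$, our module is a sum of eigenlines for
$G^3$. On each of them, $\Gal_K$ acts by the reduction of an algebraic Hecke
character, namely, a Tate twist of a product of three Jacobi sum characters.
By \cite{We52}, its conductor is prime to $p$, and its infinity type is given
by the integers $w(j)-2$. Here the embeddings of $K$ are indexed by
$(\bZ/N)^*$, up to a translation that depends on the line.

Let $f$ be the order of $p$ modulo $N$. By class field theory, the restriction
of the reduced character to inertia at a prime above $p$ is therefore the
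character $z\mapsto z^{\pm n}$ of $\bF_{p^f}^*$, where
$$
n=\sum_{i=0}^{f-1}d_ip^i
$$
and $d_0,\ldots,d_{f-1}$ are the values of $w-2$ on a coset of
$\langle p\rangle$, in one of its two cyclic orders. Every coset occurs for
some prime above $p$. A change of starting point multiplies $n$ by a power of
$p$ modulo $p^f-1$. So it suffices to show that $p^f-1$ does not divide $n$,
for the coset $\langle p\rangle$ and one starting point.

We have $-2\leq d_i\leq1$. Both bounds are attained: $w(1)=3$, and
$w(p^{-1})=0$ since $p^{-1}\chi_i=-v_i\notin\Sigma$. Thus,
$$
-2\,\frac{p^f-1}{p-1}<n<\frac{p^f-1}{p-1}.
$$
If $p=3$, divisibility would force $n=0$. This is impossible, as the first
non-zero $d_i$ is prime to $3$.

If $p=2$, divisibility would force $n=0$ or $n=1-2^f$. By (c), the $i$-th
coordinate of $\chi_i$ exceeds $1/2$. Hence $2\chi_i\in\Sigma$ for all $i$,
that is, $w(2)=3$. So we may start with $d_0=d_1=1$. Then $n\equiv3\pmod4$,
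which excludes both values.
\end{proof}

\begin{proposition}\label{prop:crit}
If $\Gamma$ has a $p$-admissible matrix, then $\Cer(C_\Gamma)\neq0$.
\end{proposition}

\begin{proof}
Put $e':=|G|^3e\in\bZ[G^3]$ and $\xi:=e'\Delta\in\CH^2(X_{\bar K})$. By Lemma
\ref{lem:red}, we have $\tau(\xi)=|G|^3\tau(\Delta)\neq0$. Let
$A\subset\CH^2(X_{\bar K})$ be the divisible subgroup of algebraically trivial
classes.

Assume that $\Cer(C)=0$. Equivalently, the modified diagonal cycle of $C$ has
finite order modulo $A$ (see \cite[Thm.~1.5.5]{Zh10} and \cite{MY16}). That
cycle differs from $\Delta$ by a combination of curves, each having a constant
coordinate. Such a curve is invariant modulo $A$ under one factor of $G^3$,
and so $e'$ maps it into $A$. Hence a non-zero multiple of $\xi$ lies in $A$.
Applying $e'$ once more, we find $n\geq1$ such that $n\xi\in e'A$.

The complex Abel--Jacobi map sends $A$ into the subtorus associated with a
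Hodge substructure of type $\{(2,1),(1,2)\}$. By Lemma \ref{lem:hodge}, it
vanishes on $e'A$. On the other hand, it is injective on the torsion of $A$
(see \cite{Mu85}; the Chow group over $\bar K$ injects into that over $\bC$).
So $e'A$ is a $\bQ$-vector space, stable under $\Gal_K$.

Let $\xi'$ be the unique element of $e'A$ such that $n\xi'=n\xi$. Then
$\xi-\xi'$ is a $\Gal_K$-invariant torsion class. Moreover, $\tau(\xi')=0$,
since $\tau$ kills every divisible subgroup. Let $\xi''$ be the $p$-primary
component of $\xi-\xi'$. Then $\tau(e\xi'')=\tau(\xi'')=\tau(\xi)\neq0$, so
that $e\xi''\neq0$.

Bloch's map \cite{Bl79} from the $p$-primary torsion of $\CH^2(X_{\bar K})$ to
$H^3(X_{\bar K},\bQ_p/\bZ_p(2))$ commutes with $\Gal_K$ and $G^3$. It is
injective, as a consequence of the Merkurjev--Suslin theorem (see
\cite[Cor.~4]{CSS83}). Since the integral cohomology of $X$ is torsion-free, a
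suitable multiple of $e\xi''$ gives a non-zero invariant in
$eH^3(X_{\bar K},\bZ/p(2))$. This contradicts Lemma \ref{lem:inv}.
\end{proof}

\subsection{Classification}

It remains to produce admissible matrices. This is easy when $\Gamma$ has many
points on one of the six circles.

\begin{lemma}\label{lem:grid}
Let $\Gamma$ have order prime to $6$, and let $L$ be one of the six circles,
not containing $\Gamma$. Put $m:=|\Gamma\cap L|$. Then $\Gamma$ has a
$3$-admissible matrix in each of the following cases:

\smallskip

\noindent
{\rm (i)} $L=\{u_i=0\}$ and $m\geq7$.

\smallskip

\noindent
{\rm (ii)} $L=\{u_i=u_j\}$ and $m\geq11$.
\end{lemma}

\begin{proof}
Let $n$ be the index of $\Gamma\cap L$ in $\Gamma$. Then $n\geq5$ and $n$ is
prime to $6$. The existence of an admissible matrix is not affected by a
permutation of the coordinates.

(i) Let $L=\{u_1=0\}$. Choose $\alpha_1,\alpha_2,\alpha_3\in\frac1n\bZ$ with
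sum $1$, such that $\alpha_1-\frac13$, $\alpha_2$, $\alpha_3$ all lie in
$[\frac17,\frac13)$. For $n=5$ take $(3,1,1)/5$, and for $n=7$ take
$(4,2,1)/7$. For $n\geq11$ take $\alpha_2=\alpha_3$ in
$(\frac16,\frac{11}{42}]$, an interval of length greater than $\frac1{11}$.

The real numbers $\beta_i$ such that
$v_i:=(\alpha_i,\beta_i,1-\alpha_i-\beta_i)$ represents an element of $\Gamma$
form a coset of $\frac1m\bZ$. These three cosets have sum $\frac1m\bZ$. The
rows $v_i$ form a $3$-admissible matrix provided that
$\beta_1+\beta_2+\beta_3=1$ and
$$
\beta_1\in(\tfrac23-\alpha_1,\tfrac13),\qquad
\beta_2\in(\tfrac23-\alpha_2,\tfrac23),\qquad
\beta_3\in(\tfrac13-\alpha_3,\tfrac13).
$$
Each interval has length at least $\frac1m$. Its endpoints have denominators
divisible by $3$, and so are not in the coset. Hence each interval meets its
coset. The resulting sums $\beta_1+\beta_2+\beta_3$ are consecutive elements of
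$\frac1m\bZ$. The least is smaller than $\frac23+\frac3m<1+\frac1m$, and the
greatest is larger than $\frac43-\frac3m>1-\frac1m$. So $1$ is among them.

(ii) Let $L=\{u_2=u_3\}$. Choose $r\in\frac1n\bZ$ such that
$|r-\frac13|\leq\frac1{15}$. The triples
$$
v_2:=(1-2s,\,s+\tfrac r2,\,s-\tfrac r2),\qquad
v_3:=(1-2s',\,s'-\tfrac r2,\,s'+\tfrac r2)
$$
represent elements of $\Gamma$ when $s$ and $s'$ run over two opposite cosets
of $\frac1m\bZ$. Neither coset contains $\frac13$. So we may choose $s,s'$ in
$(\frac13,\frac13+\frac1m)$. Then $s+s'-\frac23$ lies in $\frac1{3m}\bZ$ and in
$(0,\frac2m)$, whence
$$
\tfrac23<s+s'\leq\tfrac23+\tfrac5{3m}<\tfrac56 .
$$
It follows that
$$
v_1:=(1,1,1)-v_2-v_3=(2s+2s'-1,\,1-s-s',\,1-s-s')
$$
satisfies (b) and (c). So do $v_2$ and $v_3$, since
$\frac1m<\frac2{15}\leq\frac r2\leq\frac15$.
\end{proof}

\begin{theorem}\label{thm:main}
Let $C=C_\Gamma$ be an abelian cover of the projective line, branched at three
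points, of degree prime to $6$ and of genus at least $2$. Then the following
conditions are equivalent:

\smallskip

\noindent
{\rm (i)} The Ceresa cycle of $C$ has finite order modulo algebraic
equivalence.

\smallskip

\noindent
{\rm (ii)} $C$ is hyperelliptic.

\smallskip

\noindent
{\rm (iii)} $\Gamma$ is special.
\end{theorem}

\begin{proof}
The implications (iii)$\Rightarrow$(ii)$\Rightarrow$(i) are clear. We show
that $\Cer(C_\Gamma)\neq0$ if $\Gamma$ is not special. Since $C_\Gamma$
dominates the curves attached to its subgroups, we may assume that every proper
subgroup of $\Gamma$ is special.

The six subgroups of order $5$ of $\bT$ lie on the six circles. So if
$|\Gamma|$ is prime, then it is at least $7$, and Corollary \ref{cor:prime}
applies.

Otherwise, let $\Gamma'$ be a proper subgroup of largest order. Then
$\Gamma'=\Gamma\cap L$ for one of the six circles $L$. By Lemma \ref{lem:grid}
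and Proposition \ref{prop:crit}, only two cases remain. Either $|\Gamma|=25$;
or $|\Gamma|\in\{35,49\}$, $|\Gamma'|=7$ and, after permuting the coordinates,
$L=\{u_1=u_2\}$.

We list these groups up to permutation of the coordinates. A non-special group
of order $25$ is the $5$-torsion of $\bT$, or is generated by
$(1,5j,-1-5j)/25$ or $(1,1+5j,-2-5j)/25$, where $j$ is prime to $5$. A
transposition changes $j$ to $-j$, so we may take $j\in\{1,2\}$. In order $49$,
the $7$-torsion of $\bT$ is excluded, since it has the non-special subgroup
generated by $(1,2,4)/7$. So $\Gamma$ is generated by $(1,1+7j,-2-7j)/49$,
where we may take $j\in\{1,2,3\}$. In order $35$, we may assume that the
subgroup of order $5$ lies on $\{u_3=0\}$, $\{u_2=0\}$ or $\{u_1=u_3\}$.

Each of these eleven groups has an admissible matrix. In the following table,
all triples are to be divided by $N$.
$$
\begin{array}{c|c|c|ccc}
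N&\text{generator}&p&v_1&v_2&v_3\\ \hline
5&\text{(not cyclic)}&3&(3,1,1)&(1,3,1)&(1,1,3)\\
25&(1,5,19)&3&(16,5,4)&(3,15,7)&(6,5,14)\\
25&(1,10,14)&3&(13,5,7)&(4,15,6)&(8,5,12)\\
25&(1,6,18)&2&(6,11,8)&(9,4,12)&(10,10,5)\\
25&(1,11,13)&3&(14,4,7)&(8,13,4)&(3,8,14)\\
35&(1,29,5)&3&(16,9,10)&(9,16,10)&(10,10,15)\\
35&(1,15,19)&3&(19,5,11)&(6,20,9)&(10,10,15)\\
35&(1,8,26)&2&(6,13,16)&(14,7,14)&(15,15,5)\\
49&(1,8,40)&3&(20,13,16)&(15,22,12)&(14,14,21)\\
49&(1,15,33)&2&(11,18,20)&(17,10,22)&(21,21,7)\\
49&(1,22,26)&3&(25,11,13)&(10,24,15)&(14,14,21)
\end{array}
$$
In the cyclic cases, each triple $v_i$ is congruent modulo $N$ to its first
entry times the generator. Proposition \ref{prop:crit} completes the proof.
\end{proof}

\begin{corollary}
Let $N$ be prime to $6$. Let $a,b,c$ be non-zero elements of $\bZ/N$ which
generate that group and have sum $0$. Then the Ceresa cycle of the smooth
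projective model of $y^N=x^a(1-x)^b$ has infinite order modulo algebraic
equivalence if and only if $a,b,c$ are pairwise distinct.
\end{corollary}

\begin{remarks}
(i) The Ceresa cycle of a hyperelliptic curve is zero when the base point is a
Weierstrass point. So the conditions of Theorem \ref{thm:main} also
characterize the covers whose Ceresa cycle is torsion modulo rational
equivalence for some base point.

\smallskip

\noindent
(ii) The vanishing of $K_4(\bZ)$ and $K_8(\bZ)$ is used only in Lemma
\ref{lem:soule}. It is not needed for the primes $\ell$ that satisfy
Vandiver's conjecture.
\end{remarks}

\end{document}
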